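\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper,body={16cm,23cm}]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Im}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
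\newcommand{\ra}{\rangle}
\newcommand{\sm}[4]{\bigl(\begin{smallmatrix}#1 & #2 \\ #3 & #4 \end{smallmatrix}\bigr)}

\begin{document}
\title{Uniform vanishing of Galois cohomology groups\\ for elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}
Let $E$ be an elliptic curve over a number field $F$ of degree $d$, and let $G_i$ be the Galois group of $F(E[p^i])/F$. We prove that $H^1\bigl(G_i,E[p^i]\bigr)$ vanishes for all $i$ as soon as the prime $p$ exceeds $C_\eps d^{3+\eps}$, with no hypothesis on $E$ or on $F$. The best published bound is exponential in $d$. For $p>C_\eps d^{6+\eps}$ we show that $G_1$ contains a non-trivial homothety, so that the cohomology vanishes in every degree. We give applications to composite level and to local and global divisibility.

\section{Introduction}
Let $F$ be a number field of degree $d$, let $E/F$ be an elliptic curve and let $p$ be a prime. For $i\geq 1$ write $G_i\leq \GL_2(\ZZ/p^i)$ for the Galois group of $F(E[p^i])/F$, and put $G=G_1$. The group $H^1\bigl(G_i,E[p^i]\bigr)$ consists of the classes in $H^1\bigl(F,E[p^i]\bigr)$ that die over the division field. It is therefore an obstruction in Kolyvagin's method and in local-global questions about divisibility.

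For $F=\QQ$, Lawson and Wuthrich~\cite{LW} determined when $H^1\bigl(G,E[p]\bigr)$ vanishes, and they showed that $H^1\bigl(G_i,E[p^i]\bigr)=0$ for all $i$ if $p>11$. Over other fields they assume that $F\cap\QQ(\mu_p)=\QQ$, and their result leaves room for finitely many exceptional curves at every prime $p\equiv 2\pmod 3$ above $17$. Our first theorem says that there are no exceptions once $p$ exceeds a fixed power of the degree. Throughout, $\eps>0$ is arbitrary and $C_\eps$ is an effective constant depending only on $\eps$.

\begin{thm}\label{thm1}
Let $E$ be an elliptic curve over a number field of degree $d$. If $p>C_\eps\, d^{3+\eps}$, then
\[ H^1\bigl(G_i,E[p^j]\bigr)=0\qquad\text{for all } i\geq j\geq 1. \]
More generally, $H^n\bigl(G_i,E[p^j]\bigr)=0$ for all $i\geq j\geq 1$ if $p>C_\eps\bigl((n+1)d\bigr)^{3+\eps}$.
\end{thm}

The closest earlier result is due to \c{C}iperiani and Stix. The proof of Theorem~B in~\cite{CS}, together with the torsion bound of Merel and Oesterl\'e~\cite{Merel,DKSS}, gives the vanishing of $H^1$ for $p>(2^d+2^{d/2})^2$. Cha~\cite{Cha} proved vanishing under local hypotheses at $p$. Over $\QQ$, Lombardo and Tronto~\cite{LT} bounded the exponent of the groups that do not vanish.

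At the price of a larger exponent, we can treat all cohomological degrees at once.

\begin{thm}\label{thm2}
Let $E$ be an elliptic curve over a number field of degree $d$. If $p>C_\eps\, d^{6+\eps}$, then $G$ contains a non-trivial homothety, and $H^n\bigl(G_i,E[p^j]\bigr)=0$ for all $n\geq 0$ and all $i\geq j\geq 1$.
\end{thm}

David~\cite{David} found many more homotheties in $G$, but for $p$ above a bound that also involves the class number and the discriminant of $F$.

Both theorems follow from a statement about isogenies. If $E[p]$ is reducible, we write the Galois action on it as $\sm{\psi}{*}{0}{\chi}$.

\begin{thm}\label{thm3}
Let $r\neq s$ be coprime integers. Let $E$ be an elliptic curve over a number field of degree $d$ such that $E[p]$ is reducible and $\psi^r=\chi^s$. Then $p\leq C_\eps\bigl((|r|+|s|)\,d\bigr)^{3+\eps}$.
\end{thm}

The relation that governs $H^1\bigl(G,E[p]\bigr)$ is $\psi=\chi^2$. Bounds on torsion say nothing about it, because the points in the kernel of the isogeny then generate an extension of degree at least $(p-1)/2d$. The cases $rs=0$, which are those of a rational torsion point, are included because they are needed for $i>1$; we have not tried to optimize them. Banwait and Derickx~\cite{BD} bound $p$ for many other kinds of isogeny characters, with bounds that are doubly exponential in $d$.

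To prove Theorem~\ref{thm3}, we form from the conjugates of $E$ a divisor of degree at most $d$ on $X_1(p)$. By Kato's theorem, its class only involves newforms for which a certain twisted $L$-value vanishes. This use of $L$-values goes back to Merel~\cite{Merel,Merel2}. The usual next step is to reduce modulo a small prime, which is what makes the known bounds exponential. We use heights instead. The vanishing gives a linear relation among the Hecke translates of the divisor, and a gap principle shows that these translates are too close to orthogonal to satisfy it. The gap principle is a version of Mumford's~\cite{Mumford}; Parent~\cite{Parent} has combined Mumford's method with the winding quotient to bound heights of quadratic points. We also borrow the local analysis of heights from Gross and Zagier~\cite{GZ}, interpolation determinants from Laurent~\cite{Laurent}, and an argument on isogeny trees from Elkies~\cite{Elkies}.

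One would like a bound in Theorem~\ref{thm1} that is linear in $d$. This would be best possible by Proposition~\ref{lower_prop}, but we are not able to prove it.

Section~\ref{sec:prelim} contains the group theory, and Section~\ref{sec:main} deduces Theorems~\ref{thm1} and~\ref{thm2} from Theorem~\ref{thm3}. Sections~\ref{sec:heights} and~\ref{sec:pairs} give upper and lower bounds for the height pairing on $X_1(p)$. Theorem~\ref{thm3} is proved in Section~\ref{sec:isogeny}. Section~\ref{sec:appl} contains the applications and the lower bound.

\section{Preliminaries and notation}\label{sec:prelim}
We write $\GG_k$ for the absolute Galois group of a number field $k\subset\bar\QQ$ and $\omega\colon\GG_\QQ\to\FF_p^\times$ for the cyclotomic character. The restriction of $\omega$ to $\GG_F$ has order at least $(p-1)/d$. It is the determinant of $E[p]$, so it equals $\psi\chi$ in the reducible case. The letter $\ell$ denotes a prime, and $\ee(z)=\exp(2\pi\sqrt{-1}\,z)$. Constants implied by $O$ and $\ll$ are absolute.

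The next three lemmas are variations on arguments in~\cite{CS} and~\cite{LW}.

\begin{lem}\label{homothety_lem}
If $G$ contains a non-trivial homothety, then $H^n\bigl(G_i,E[p^j]\bigr)=0$ for all $n\geq0$ and $i\geq j\geq 1$.
\end{lem}
\begin{proof}
The $p^{i-1}$-th power of a lift to $G_i$ is a scalar $u\not\equiv 1\pmod p$. A central element acts trivially on cohomology, so the unit $u-1$ kills these groups.
\end{proof}

\begin{lem}\label{borel_lem}
If $p>3d+1$ and $G$ contains no non-trivial homothety, then $E[p]$ is reducible.
\end{lem}
\begin{proof}
The group $G$ embeds into $\PGL_2(\FF_p)$ and does not contain $\SL_2(\FF_p)$. Suppose it is irreducible. By Dickson's classification~\cite[\S2]{Serre}, it is cyclic of order dividing $p+1$, dihedral, or one of $A_4$, $S_4$, $A_5$. A cyclic quotient of order dividing $p-1$ then has order at most $3$. But $\det G$ has order at least $(p-1)/d>3$.
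\end{proof}

\begin{lem}\label{weights_lem}
Suppose $p>2$, that $E[p]$ is reducible and that $H^n\bigl(G_i,E[p^j]\bigr)\neq0$. Then $\psi^r=\chi^s$ for some integers with $r-s=1$ and $|r|+|s|\leq 2n+1$.
\end{lem}
\begin{proof}
Let $U$ be the kernel of $(\psi,\chi)$ in $G_i$. Its index is prime to $p$, so $H^n\bigl(U,E[p^j]\bigr)$ has a non-zero $G_i$-invariant. The kernels of the maps $G_{k+1}\to G_k$ are submodules of $\Mat_2(\FF_p)$. Hence $U$ has a filtration by normal subgroups of $G_i$ with quotients of order $p$, on which $G_i$ acts by $1$ or by $(\psi/\chi)^{\pm1}$. An automorphism $u\in\FF_p^\times$ of $\ZZ/p$ acts on the line $H^a(\ZZ/p,\FF_p)$ by $u^{-\lceil a/2\rceil}$. By the Hochschild--Serre spectral sequence, every composition factor of $H^n\bigl(U,E[p^j]\bigr)$ is therefore $\psi(\psi/\chi)^k$ or $\chi(\psi/\chi)^k$ with $|k|\leq n$. One of these must be trivial.
\end{proof}

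\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{sec:main}
In this section we assume Theorem~\ref{thm3}. We may suppose that $p>6d+1$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose $H^n\bigl(G_i,E[p^j]\bigr)\neq 0$. Then $E[p]$ is reducible by Lemmas~\ref{homothety_lem} and~\ref{borel_lem}, and we apply Theorem~\ref{thm3} to the relation given by Lemma~\ref{weights_lem}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Lemma~\ref{homothety_lem}, it is enough to bound $p$ when $G$ contains no non-trivial homothety. Then $E[p]$ is reducible. The image $T$ of $(\psi,\chi)$ in $(\FF_p^\times)^2$ meets the diagonal trivially, since the $p$-th power of $\sm{u}{*}{0}{u}$ is the scalar $u$. Thus $|T|\leq p-1$.

At a place above $p$, the curve becomes semistable over a local field of absolute ramification index $e\leq 6d$. Let $\theta$ be the fundamental character from its inertia group onto $\FF_p^\times$. By Raynaud's theorem~\cite[Cor.~3.4.4]{Raynaud}, or by the theory of the Tate curve, $(\psi,\chi)$ restricts to $(\theta^a,\theta^b)$ with $0\leq a,b\leq e$. Since $\psi\chi=\theta^e$ and $e<p-1$, we have $a+b=e$. Also $a\neq b$, as $T$ meets the diagonal trivially.

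Put $g=\gcd(a,b)$, $r=b/g$ and $s=a/g$. The image of inertia has order at least $(p-1)/g$, hence index at most $g$ in $T$. So $\psi^r=\chi^s$ holds over an extension of $F$ of degree at most $g$. As $(r+s)gd\leq 6d^2$, Theorem~\ref{thm3} gives the result.
\end{proof}

\section{Heights on the modular curve}\label{sec:heights}
In the next three sections $p$ is large and $j$ denotes the modular invariant. Let $Y\subset X$ be the models of $Y_1(p)\subset X_1(p)$ over $\QQ$ in which a point of $Y$ is a pair $x=(E_x,P_x)$ with $P_x$ of order $p$. Let $J$ be the Jacobian of $X$ and $V=J(\bar\QQ)\otimes\CC$. We view a divisor as an element of $V$ by subtracting a multiple of a cusp. By the Manin--Drinfeld theorem, the choice of cusp is irrelevant.

The N\'eron--Tate pairing is a positive definite hermitian form on $V$. For divisors $A$ and $B$ of degree zero with disjoint supports,
\begin{equation}\label{neron_eq}
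 \la A,B\ra=-\sum_v (A,B)_v ,
\end{equation}
where N\'eron's local symbols are normalized by $(A,\dv f)_v=-\log|f(A)|_v$; see~\cite{Gross}. Here and below, $\sum_v$ runs over the places of a sufficiently large number field $k$, with the weights $[k_v:\QQ_v]/[k:\QQ]$.

Let $h$ be the absolute logarithmic height and $j^*(x)=j(E_x/\la P_x\ra)$. Put
\[ H(x)=h\bigl(j(x)\bigr)+\log p,\qquad c_v(x)=\tfrac1p\bigl(\log^+|j(x)|_v+\log^+|j^*(x)|_v\bigr). \]
The stable Faltings height $h_{\mathrm{Fal}}$ satisfies $\max(1,h_{\mathrm{Fal}})\asymp 1+h(j)$, and it changes by at most $\frac12\log n$ under an isogeny of degree $n$. Hence $H(y)\ll H(x)+\log n$ if $E_y$ is $n$-isogenous to a conjugate of $E_x$, and
\begin{equation}\label{cv_eq}
 \sum_v c_v(x)\ll H(x)/p .
\end{equation}
We will approximate the local symbols by symmetric functions $g_v(x,y)\geq 0$, defined for $x\neq y$ and extended bilinearly to divisors.

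\subsection{Finite places}
We use the following models of $X$; see~\cite[V.2]{DR} and~\cite[Chapters~10 and~13]{KM}. For $v\nmid p$ the model is smooth, and it is a fine moduli space away from the cusps. For $v\mid p$ we take the compactified coarse moduli scheme of balanced $\Gamma_1(p)$-structures over $\ZZ_p[\mu_p]$. Its special fibre consists of two smooth Igusa curves, which cross once above each supersingular $j$-invariant. Away from the cusps, its completed local rings are the invariants of the deformation rings under groups of order at most $6$. At a crossing, the deformation ring has an equation $uu'=\pi$ with $\pi$ a uniformizer.

Each residue class in $X(\CC_v)$ therefore has a coordinate $z$ identifying it with the disc $|z|<1$ or with an annulus $e^{-\delta}<|z|<1$, where $\delta\leq 6\log p/(p-1)$. Annuli occur only for $v\mid p$, and then there are at least $(p-1)/12$ of them. We orient them so that $|z|\to1$ towards the first Igusa curve.

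On each residue class either $|j|\leq 1$ or $|j|>1$. In the second case the class is a disc around a cusp of width $w\in\{1,p\}$, and we choose $z$ so that the Tate parameter is $q=z^w$. Then $|j|=|z|^{-w}$ and $|j^*|=|z|^{-p/w}$, so $-\log|z(x)|\leq c_v(x)$.

Set $g_v(x,y)=0$ if $x$ and $y$ lie in different residue classes. Otherwise let $g_v$ be the Green function of their class,
\[ g_v(x,y)=-\log|z(x)-z(y)|-\delta^{-1}\log|z(x)|\,\log|z(y)|\geq0, \]
where the last term is omitted for a disc. For $v\nmid p$ this is the intersection multiplicity, so $(A,B)_v=g_v(A,B)$.

For $v\mid p$, let $\theta$ be $0$ on the discs of the first Igusa curve, $1$ on those of the second, and $-\delta^{-1}\log|z|$ on the annuli. Let $\Sigma_p\gg p^2/\log p$ be the sum of $\delta^{-1}$ over all annuli. The outgoing slopes of $g_v(A,\cdot)$ at the two vertices of the skeleton add up to $-\theta(A)$ and $\theta(A)$, and those of $\theta$ add up to $\Sigma_p$ and $-\Sigma_p$. So $g_v(A,\cdot)+\theta(A)\theta(\cdot)/\Sigma_p$ is harmonic apart from its logarithmic singularities at $A$. This property characterizes the local symbol, whence
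\begin{equation}\label{atp_eq}
 (A,B)_v=g_v(A,B)+\theta(A)\theta(B)/\Sigma_p .
\end{equation}

\subsection{Infinite places}
Here $Y(\CC)=\Gamma_1(p)\backslash\HH$, with the metric of curvature $-1$. Let $k_t$ be its heat kernel, put $t_0=16\log p$, and define
\[ g_v(x,y)=2\pi\int_0^{t_0}k_t(x,y)\,dt=\sum_{\gamma\in\Gamma_1(p)} g_\HH\bigl(\dist(\tau,\gamma\tau')\bigr). \]
Here $\tau$ and $\tau'$ lift $x$ and $y$, and $g_\HH$ is the same integral for the heat kernel of $\HH$. The function $g_\HH(\rho)$ is decreasing, it is at most $\log\coth(\rho/2)$, and its integral over $\HH$ is $2\pi t_0$.

We claim that
\[ \#\bigl\{\gamma : \dist(\tau,\gamma\tau')\leq \rho\bigr\}\leq 1+O\bigl((1+c_v(x))(e^\rho-1)\bigr). \]
Conjugate the group so that $\tau$ is in the standard fundamental domain of $\SL_2(\ZZ)$, and let $w$ be the width of $\infty$. Then $\Imm(\tau)/w\ll 1+c_v(x)$. The only elements that move a point near $\tau$ by less than a small absolute constant are translations by multiples of $w$. This proves the claim for small $\rho$. It also shows that discs of a small fixed radius around the orbit of $\tau$ overlap $O(1+c_v(x))$ times, and comparing areas gives the claim for the other $\rho$.

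Partial summation now gives $k_2(x,x)\ll 1+c_v(x)$ and
\begin{equation}\label{garch_eq}
 g_v(x,y)\leq \log^+\bigl(1/\dist(x,y)\bigr)+O\bigl((1+c_v(x))\log p\bigr).
\end{equation}
By Selberg's theorem~\cite{Selberg}, the spectrum of the Laplacian on the complement of the constants lies in $[3/16,\infty)$. Hence for $t\geq2$,
\[ \bigl|k_t(x,y)-1/\operatorname{vol}(Y)\bigr|\leq e^{-3(t-2)/16}\sqrt{k_2(x,x)\,k_2(y,y)} .\]
For $A$ of degree zero supported on $Y$, the function $2\pi\int_0^\infty k_t(A,\cdot)\,dt$ is thus harmonic apart from logarithmic singularities at $A$. It is $O(\sqrt{\log|1/q|})$ near a cusp, so it extends harmonically to the cusps and computes $(A,\cdot)_v$. If the absolute values of the coefficients of $A$ and $B$ have bounded sum, we obtain
\begin{equation}\label{atinfty_eq}
 (A,B)_v=g_v(A,B)+O\bigl(p^{-3}\bigl(1+c_v(|A|)+c_v(|B|)\bigr)\bigr),
\end{equation}
where $|A|$ is obtained from $A$ by taking absolute values of the coefficients.

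\subsection{The gap principle}
Put $I(x,y)=\sum_v g_v(x,y)\geq 0$.

\begin{lem}\label{jensen_lem}
Let $f$ be a regular function on $Y$ over $\bar\QQ$ with divisor of zeros $Z_f\subset Y$. Let $k\geq1$ be an integer and suppose that $|f|_v\leq B_v\max(1,|j|_v)^k$ on $Y(\CC_v)$ for all $v$. If $f(x)\neq0$, then
\[ I(x,Z_f)\leq\sum_v\log B_v+O\bigl(kH(x)\bigr). \]
\end{lem}
\begin{proof}
For finite $v$, apply Jensen's formula on the residue class of $x$, to $f$ if $|j|\leq1$ there and to $f/j^k$ otherwise. It gives
\[ g_v(x,Z_f)\leq \log B_v-\log|f(x)|_v+k\log^+|j(x)|_v .\]
For infinite $v$, let $\Delta$ be the discriminant form. The invariant function $|f\Delta^{2k}|\Imm(\tau)^{12k}$ is at most $B_ve^{O(k)}$. In a disc coordinate $z$ on $\HH$ centred above $x$, it is $(1-|z|^2)^{12k}$ times the absolute value of a holomorphic function. Apply Jensen's formula to the latter on $|z|\leq\rho$, and average over $\rho$ using the distribution of $|z|$ under the heat kernel of $\HH$ at time $t_0$.

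The average of $\log^+(\rho/|z|)$ is $g_\HH$, since both have the same Laplacian and vanish at the boundary. The average of $-\log(1-\rho^2)$ is $t_0$, since $-\log(1-|z|^2)$ has hyperbolic Laplacian $1$. As $|\Delta|\Imm(\tau)^6\gg 1/\max(1,|j|)$, we find
\[ g_v(x,Z_f)\leq \log B_v-\log|f(x)|_v+2k\log^+|j(x)|_v+O(k\log p). \]
Now sum over $v$ and use the product formula.
\end{proof}

\begin{prop}\label{gap_prop}
Let $x\neq y$ be points of $Y(\bar\QQ)$ without complex multiplication. Then
\begin{align*}
 \la x,y\ra&=-I(x,y)+O\bigl((H(x)+H(y))/p^2\bigr),\\
 \la x,x\ra&\geq \tfrac1{12}H(x)-O\bigl((1+H(x)/p)\log p\bigr).
\end{align*}
\end{prop}
\begin{proof}
Let $Z$ and $Z'$ be the divisors of zeros of $j$ and $j-1728$. They have degree $n_0=(p^2-1)/2$ and vanish in $V$. Apply~\eqref{neron_eq} to $A=x-Z/n_0$ and $B=y-Z'/n_0$. By~\eqref{cv_eq}, \eqref{atp_eq} and~\eqref{atinfty_eq},
\[ \la x,y\ra=-I(x,y)+\frac{I(x,Z')+I(y,Z)}{n_0}-\frac{I(Z,Z')}{n_0^2}+O\Bigl(\frac{H(x)+H(y)}{p^2}\Bigr). \]
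Lemma~\ref{jensen_lem} gives $I(x,Z')\ll H(x)$, $I(y,Z)\ll H(y)$ and $I(Z,Z')\ll n_0\log p$. This proves the first formula.

For the second we use the sixfold differential
\[ \Xi=\Delta\cdot(dq/q)^6=\frac{(dj)^6}{j^4(j-1728)^3}, \]
which has no zeros or poles on $Y$. Choose a function $\phi$ without zeros or poles on $Z$ such that $\phi(x)=0$ and $(d\phi)^6=\Xi$ at $x$. Define
\[ g_v(x,x)=\lim_{y\to x}\bigl(g_v(x,y)+\log|\phi(y)|_v\bigr). \]
With this definition the first formula also holds for $y=x$: apply~\eqref{neron_eq} to $A$ and $B-\dv\phi$, and use the product formula for $\phi(Z)$. It remains to bound $g_v(x,x)$ from above.

If $v$ is finite, then $6g_v(x,x)\leq\log|\Xi/(dz)^6|$ at $x$. On the disc around a cusp this is at most $(w-6)\log|z(x)|\leq-\log|j(x)|_v+6c_v(x)$. The second expression for $\Xi$ shows that it is regular at the generic points of the special fibre. By normality, it is a section of the sixth power of the dualizing sheaf away from the cusps. That sheaf is generated by $dz$ on a disc and by $dz/z$ on an annulus. So $g_v(x,x)\leq0$ on the other discs and $g_v(x,x)\leq\delta$ on the annuli.

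If $v$ is infinite, then~\eqref{garch_eq} gives
\[ 6g_v(x,x)\leq\log\bigl(|\Delta|\Imm(\tau)^6\bigr)+O\bigl((1+c_v(x))\log p\bigr), \]
and the first term is at most $-\frac12\log^+|j(x)|_v+O(1)$. Summing over $v$ and using~\eqref{cv_eq} finishes the proof.
\end{proof}

\section{Bounding the intersection of two points}\label{sec:pairs}
Proposition~\ref{gap_prop} does not prevent a few points from almost cancelling in $V$. For that we need an upper bound on $I(x,y)$.

\begin{prop}\label{pair_prop}
Let $x\neq y$ be points of $Y(\bar\QQ)$. Then
\[ I(x,y)\ll \bigl(H(x)+H(y)\bigr)/\sqrt p+\log p. \]
The term $\log p$ can be omitted unless there is an isogeny $E_x\to E_y$ of degree prime to $p$.
\end{prop}

Let $\Sigma\subset E_x\times E_y$ be the group generated by $(P_x,P_y)$, let $\Theta$ be the product principal polarization, and put $b=\lfloor\sqrt p/8\rfloor$. Call the pair $(x,y)$ \emph{exceptional} if $\Sigma$ lies on an elliptic curve $B\subset E_x\times E_y$ with $B\cdot\Theta\leq\sqrt p$. The proposition follows from Lemmas~\ref{det_lem} and~\ref{exc_lem} below.

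\begin{lem}\label{zero_lem}
If $\Sigma$ lies on an effective divisor numerically equivalent to $4b\Theta$, then $(x,y)$ is exceptional.
\end{lem}
\begin{proof}
The divisor has $\Theta$-degree $8b\leq\sqrt p$. So it has an irreducible component $C$, of degree $a=C\cdot\Theta\leq\sqrt p$, which contains $n\geq a\sqrt p$ points of $\Sigma$. The Hodge index theorem gives $0\leq C^2\leq a^2/2$. If no non-zero element of $\Sigma$ stabilized $C$, then intersecting $C$ with its translates would give $n(n-1)\leq(p-1)a^2/2$, which is false.

So $C$ is stable under $\Sigma$ and is pulled back from the quotient by $\Sigma$. Then $p$ divides $C^2\leq p/2$, whence $C^2=0$. Thus $C$ is an elliptic curve containing $\Sigma$.
\end{proof}

\begin{lem}\label{det_lem}
If $(x,y)$ is not exceptional, then $I(x,y)\ll \bigl(H(x)+H(y)\bigr)/\sqrt p$.
\end{lem}
\begin{proof}
We construct a function that vanishes to high order at $y$ but not at $x$. The functions
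\[ \theta_{m,\mu}(\tau,z)=\sum_{k\equiv\mu\ (2m)}\ee\bigl(k^2\tau/4m+kz\bigr),\qquad \mu\in\ZZ/2m, \]
form a basis of the sections of the $m$-th power of a line bundle of degree $2$ on $\CC/(\ZZ\tau+\ZZ)$. Take $m=2b$. For $u=(u_1,u_2)\in\frac1p\ZZ^2$ put $z_u=u_1\tau+u_2$ and, with $\eta$ the Dedekind function,
\[ \vartheta_\mu(\tau,u)=\frac{\ee(mu_1z_u)\,\theta_{m,\mu}(\tau,z_u)}{\eta(\tau)}
=\frac1{\eta(\tau)}\sum_{k\equiv\mu\ (2m)}\ee\Bigl(\frac{(k+2mu_1)^2}{4m}\,\tau+ku_2+mu_1u_2\Bigr). \]
Changing $u$ by an element of $\ZZ^2$ multiplies the vector $\vartheta=(\vartheta_\mu)$ by a $p$-th root of unity. If $\gamma$ is one of the two standard generators of $\SL_2(\ZZ)$, then $\vartheta(\gamma\tau,u)$ is $\vartheta(\tau,u\gamma)$ multiplied by a constant matrix of finite order; see~\cite[\S5]{EZ}.

For a subset $S\subset\{0,\dots,p-1\}$ with $N=16b^2$ elements, consider the determinant
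\[ \Phi=\det\bigl(\vartheta_\mu(\tau,nu)\,\vartheta_{\mu'}(\tau',nu')\bigr)_{(\mu,\mu'),\ n\in S}\,. \]
By these transformation laws, some power $\Phi^e$ depends only on the two points of $Y(\CC)$ given by $(\tau,z_u)$ and $(\tau',z_{u'})$. By Lemma~\ref{zero_lem}, we can choose $S$ such that $\Phi^e(x,y)\neq0$.

\emph{Size.} Let $u$ and $u'$ run over the non-zero classes modulo $\ZZ^2$. The expansions of the functions $\Phi^e$ in $q=\ee(\tau)$ and $q'=\ee(\tau')$ have cyclotomic integers as coefficients and exponents at least $-eN/24$. They are permuted by $\GG_\QQ$, which acts by multiplying $u_2$ and $u'_2$. So their $k$-th elementary symmetric function is a polynomial in $\ZZ[j(\tau),j(\tau')]$ of degree at most $keN$ in each variable. Therefore $f=\Phi^e(\cdot,y)$ is a regular function on $Y$ over $\bar\QQ$, and at finite places
\[ |f|_v\leq \max(1,|j(y)|_v)^{eN}\max(1,|j|_v)^{eN}. \]
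On the fundamental domain of $\SL_2(\ZZ)$ we have $|\vartheta_\mu|\ll|\eta|^{-1}\ll\max(1,|j|)$, uniformly in $u$. So the same bound holds at every infinite place with an extra factor $O(p)^{eN}$.

\emph{Vanishing.} Let $(\tau',u)$ represent $y$, take $u'=u$, and let $\tau$ be near $\tau'$. The non-zero function
\[ \Psi=\theta_{1,0}(\tau,z)\,\theta_{1,1}(\tau',z')-\theta_{1,1}(\tau,z)\,\theta_{1,0}(\tau',z') \]
is divisible by $\tau-\tau'$ when evaluated at $z=n(u_1\tau+u_2)$ and $z'=n(u_1\tau'+u_2)$. The $4b^2$ products $\Psi^b\,\theta_{b,\mu}(\tau,z)\,\theta_{b,\mu'}(\tau',z')$ are linearly independent functions of $(z,z')$ for every $\tau$. They lie in the span of the $\theta_{2b,\mu}(\tau,z)\,\theta_{2b,\mu'}(\tau',z')$, so near $\tau'$ they extend to a basis of it that is holomorphic in $\tau$. In this basis, $4b^2$ rows of our matrix are divisible by $(\tau-\tau')^b$. Hence $f$ vanishes at $y$ to order at least $4b^3e$.

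Lemma~\ref{jensen_lem} now gives $4b^3e\,I(x,y)\ll 16b^2e\,\bigl(H(x)+H(y)\bigr)$.
\end{proof}

\begin{lem}\label{exc_lem}
If $(x,y)$ is exceptional, then there is an isogeny $E_x\to E_y$ of degree prime to $p$, and $I(x,y)\ll(1+H(x)/p)\log p$.
\end{lem}
\begin{proof}
The projections $\alpha\colon B\to E_x$ and $\beta\colon B\to E_y$ send $Q=(P_x,P_y)$ to $P_x$ and $P_y$. So they are isogenies, and $\deg\alpha+\deg\beta\leq\sqrt p$. This gives the first claim. Put $M=p\deg\alpha\deg\beta\leq p^2$. By~\eqref{cv_eq}, it is enough to show that $g_v(x,y)\leq c_v(x)-6\log|M|_v$ for finite $v$, and that $g_v(x,y)\ll(1+c_v(x))\log p$ for infinite $v$.

\emph{Finite places with $|j(x)|_v\leq1$.} Suppose the bound fails. Then $x$ and $y$ agree in our model modulo $\lambda^6$, for some $\lambda$ with $|\lambda|<|M|$. It follows that there is an isomorphism $\iota\colon(E_x,P_x)\to(E_y,P_y)$ modulo $\lambda$. This is clear for $v\nmid p$. For $v\mid p$, lift the points to $\tilde x$ and $\tilde y$ in the deformation space. If $\tilde x\not\equiv\gamma\tilde y$ modulo $\lambda$ for each of the at most six automorphisms $\gamma$, then a general linear combination $\phi$ of the coordinates has $\phi(\tilde x)\not\equiv\phi(\gamma\tilde y)$ for all $\gamma$. This contradicts
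\[ \prod_\gamma\bigl(\phi(\tilde x)-\phi(\gamma\tilde y)\bigr)\equiv\prod_\gamma\bigl(\phi(\tilde x)-\phi(\gamma\tilde x)\bigr)=0\pmod{\lambda^6}. \]
As $[M](t)=Mt+O(t^2)$ in a formal group, non-zero $M$-torsion points stay non-zero modulo $\lambda$. The homomorphism $\iota\alpha-\beta$ kills $Q$ and has degree at most $2\sqrt p<p$, so it is zero. Hence $\alpha$ and $\beta$ have the same kernel in characteristic zero. This forces $x=y$, a contradiction.

\emph{Finite places with $|j(x)|_v>1$.} We may assume that $x$ and $y$ lie in the same disc and that $|z(x)|=|z(y)|$, since otherwise $g_v(x,y)\leq c_v(x)$. The Tate parameters satisfy $q_x^{n}=q_y^{n'}$ with $nn'=\deg\alpha\deg\beta$, and so $n=n'$. Thus $\zeta=z(x)/z(y)\neq 1$ is an $M$-th root of unity. The bound follows from $|1-\zeta|\geq|M|$.

\emph{Infinite places.} By~\eqref{garch_eq} we may assume that $\rho=\dist(x,y)\leq1$. Choose lifts $\tau$ and $\tau'$ at distance $\rho$, and identify both period lattices with $\ZZ^2$ using the bases $(\tau,1)$ and $(\tau',1)$. This identifies $P_x$ with $P_y$. So the map $\alpha-\beta\colon H_1(B,\ZZ)\to\ZZ^2$ has determinant divisible by $p$. The two flat metrics of area one are comparable, so this determinant is $O(\deg\alpha+\deg\beta)$. It is therefore zero.

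Thus $\gamma=\beta\alpha^{-1}$ has the eigenvalues $1$ and $\deg\beta/\deg\alpha$. It carries the complex structure $\tau$ to $\tau'$, so $\gamma\neq1$. If the eigenvalues differ, then $\rho\geq|\log(\deg\beta/\deg\alpha)|\geq p^{-1/2}$. Otherwise $\gamma^{\deg\alpha}$ is a non-trivial unipotent element of $\SL_2(\ZZ)$, and it moves $\tau$ by $\gg 1/(1+\log^+|j(x)|_v)$. In both cases $1/\rho\ll\sqrt p\,(1+p\,c_v(x))$, and~\eqref{garch_eq} gives the bound.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec:isogeny}
Put $\kappa=|r|+|s|$ and $m=r+s$, so that $\psi^m=\omega^s$ and $\chi^m=\omega^r$ on $\GG_F$. We assume that
\begin{equation}\label{small_eq}
 \kappa d\leq p^{1/3-\eps}
\end{equation}
and derive a contradiction for large $p$. All terms $o(1)$ tend to zero as $p\to\infty$, at an effective rate that depends only on $\eps$.

We have $m\neq0$, as otherwise $\omega$ would be trivial on $\GG_F$. Passing to the $p$-isogenous curve exchanges $(\psi,r)$ and $(\chi,s)$, so we may assume that $s\neq0$.

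If $E$ has complex multiplication by an order $\mathcal O$, then $G$ contains a subgroup of index at most $6d$ in $(\mathcal O/p)^\times$; see~\cite[Cor.~1.5]{BC}. Every homothety $u\in G$ satisfies $u^{r-s}=1$, so $p-1\leq6\kappa d$. Hence $E$ does not have complex multiplication.

\subsection{The choice of the curve}
Let $\mathcal I$ be the set of $j$-invariants of the curves linked to $E$ over $\bar\QQ$ by an isogeny of degree prime to $p$. Let $K\subset\QQ(j(E))$ be the field such that $\GG_K$ is the stabilizer of $\mathcal I$. The set $\mathcal I$ is the restricted product of the $\ell$-isogeny trees for $\ell\neq p$, and $\GG_K$ acts on each tree.

We follow Elkies~\cite{Elkies}. In each tree, the orbit of $E$ spans a finite subtree, whose centre is a $\GG_K$-stable vertex or edge. The vertex of the centre nearest to $E$ is fixed by $\GG_F$. So we can move $E$ to these vertices by an isogeny defined over $F$, which does not change $E[p]$. We do so.

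Let $N$ be the product of the primes $\ell$ for which $\GG_K$ reverses the central edge. The conjugates of $j(E)$ in $\mathcal I$ now correspond bijectively, through the degree of the cyclic isogeny from $E$, to a set $W$ of divisors of $N$. This set is a group under multiplication modulo squares, and $|W|=[\QQ(j(E)):K]\leq d$.

Let $x=(E,P)\in Y(\bar\QQ)$, where $\GG_F$ acts on $P$ by $\psi$, and write $H=H(x)$.

\begin{lem}\label{height_lem}
We have $[K:\QQ]\,H\gg\sqrt p$.
\end{lem}
\begin{proof}
Since $(\psi/\chi)^m=\omega^{s-r}$, the character $\psi/\chi$ has order at least $(p-1)/\kappa d>d$. So at most two lines in $E[p]$ have a $G$-orbit of size at most $d$. The conjugates of $j^*(x)$ over $\QQ(j(E))$ correspond to a $G$-stable set of at most $d$ lines, so there are at most two of them.

Cross all the reversed edges and then divide by $P$. This is a cyclic isogeny of degree $pN$ between curves with $j$-invariants in $k=\QQ\bigl(j(x),j^*(x)\bigr)\subset F$, and $[k:\QQ]\leq2|W|[K:\QQ]$. Gaudron and R\'emond~\cite[Th\'eor\`eme~1.4]{GR} show that the minimal degree of an isogeny between two geometrically isogenous elliptic curves over $k$ is at most $10^{13}[k:\QQ]^2\max(h_{\mathrm{Fal}},\log[k:\QQ],1)^2$. Hence $\sqrt{pN}\ll|W|\,[K:\QQ]\,H$. Finally, $|W|$ is at most the number of divisors of $N$, which is at most $2\sqrt N$.
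\end{proof}

\subsection{A family of divisors}
The diamond operators are $\la a\ra y=(E_y,aP_y)$. The Hecke operator $T_n$ sends $y$ to the sum of the $(E_y/C,P_y+C)$ over all subgroups $C$ of order $n$ with $P_y\notin C$. These operators are defined over $\QQ$.

As the level is prime, $V$ is the orthogonal sum of eigenspaces $V_f$, indexed by the newforms $f$ of weight $2$ for $\Gamma_1(p)$. On $V_f$, the operator $T_n$ acts by $a_n(f)$ and $\la a\ra$ acts by the character of $f$. We have $|a_n(f)|\leq\sum_{k\mid n}k\ll n\log 2n$, and the adjoint of $T_\ell$ is $\la\ell\ra^{-1}T_\ell$ for $\ell\neq p$.

The group $\GG_\QQ\times\FF_p^\times$ acts on $Y(\bar\QQ)$, and it acts unitarily on $V$. Consider the surjective character
\[ \lambda\colon\GG_\QQ\times\FF_p^\times\to\FF_p^\times,\qquad \lambda(\sigma,a)=\omega(\sigma)^sa^m .\]
For $b\in\FF_p^\times$, let $D_b$ be the set $\{\gamma x:\lambda(\gamma)=b\}$, viewed as a reduced divisor. Then $\gamma D_b=D_{\lambda(\gamma)b}$. The pairs $(\sigma,\psi(\sigma)^{-1})$ with $\sigma\in\GG_F$ fix $x$ and form a subgroup of index $d$ in $\ker\lambda$. So all the $D_b$ have the same degree $d_1\leq d$. Put $\Omega=\la x,x\ra$.

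\begin{lem}\label{main_term_lem}
We have $\Omega\gg H$ and $\la x,D_1\ra=(1+o(1))\,\Omega$. For all $n$ and $b$,
\begin{equation}\label{upper_eq}
 \la x,T_nD_b\ra\leq\Omega\,\mult_x(T_nD_b)+O\bigl(\Omega\,d\,n\log^2(2n)/p^2\bigr).
\end{equation}
If $p\nmid n$, the multiplicity $\mult_x(T_nD_b)$ is at most $1$, and it is $0$ unless $n=wk^2$ with $w\in W$ and $k\in\ZZ$.
\end{lem}
\begin{proof}
Lemma~\ref{height_lem} and~\eqref{small_eq} give $H\gg p^{1/6}$. So Proposition~\ref{gap_prop} gives $\Omega\gg H$, and also~\eqref{upper_eq} because $I\geq0$.

The image of $\ker\lambda$ in $\GG_\QQ$ has index at most $\kappa$. Hence $D_1$ meets at least $[K:\QQ]/\kappa$ conjugates of $\mathcal I$, each equally often. By Lemma~\ref{height_lem}, only $O(\kappa dH/\sqrt p)$ of its points lie above $\mathcal I$. Propositions~\ref{gap_prop} and~\ref{pair_prop} now show that
\[ \la x,D_1\ra-\Omega\ll \kappa dH\log p/\sqrt p=o(\Omega). \]

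Finally, let $p\nmid n$ and suppose that $x$ occurs in $T_ny$ with $y\in D_b$. Then $j(y)$ corresponds to some $w\in W$, and $\Hom(E_y,E)$ is generated by an isogeny of degree $w$. So $n=wk^2$. Thus $n$ determines $w$, the curve $E_y$ and the isogeny up to sign, and hence $y$.
\end{proof}

\subsection{The relation given by Kato's theorem}
Put $\Phi_f(\tau)=\sum_n a_n(f)\,\ee(n\tau)/n$. This primitive of $f$ extends to the cusps, and $\Phi_f(0)=L(f,1)$.

\begin{lem}\label{kato_lem}
Let $\xi$ be a complex character of $\FF_p^\times$, and suppose that $\GG_\QQ$ acts by $\xi\circ\omega$ on some non-zero vector of $V_f$. Then $\sum_{u\in\FF_p^\times}\xi(u)\Phi_f(u/p)=0$. If $\xi$ is trivial, then also $L(f,1)=0$.
\end{lem}
\begin{proof}
Let $g$ be the newform attached to $f\otimes\bar\xi$ and $A_g$ its abelian variety. The Hecke algebra and $\Gal(\QQ(\mu_p)/\QQ)$ act on the Weil restriction of $J$ from $\QQ(\mu_p)$ to $\QQ$. By hypothesis, the isogeny factor cut out by the system of eigenvalues $(f,\xi)$ and its conjugates has positive rank over $\QQ$.

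In our model the Eichler--Shimura relation reads $T_\ell=\Fr_\ell+\ell\la\ell\ra\Fr_\ell^{-1}$. So $\Fr_\ell$ has trace $a_\ell(f)\bar\xi(\ell)=a_\ell(g)$ on the two-dimensional $(f,\xi)$-eigenspace of the Tate module. By Faltings' theorem, the factor is isogenous to a power of $A_g$. Kato~\cite[Thm.~14.2, Cor.~14.3]{Kato} proved that $A_g(\QQ)$ is finite if $L(g,1)\neq0$. Hence $L(g,1)=0$.

If $\xi$ is non-trivial, the sum in the lemma is a Gauss sum times the value at $1$ of $L(g,\cdot)$ without its Euler factor at $p$. If $\xi$ is trivial, it is $(a_p(f)-1)L(f,1)$.
\end{proof}

For $R>0$ and $b\in\FF_p^\times$, define
\[ \Lambda(R,b)=\sum_{p\nmid n}\frac{e^{-n/R}}{n}\,T_nD_{bn^{-s}} . \]
Such series converge in the finite-dimensional space $J(\QQ(\mu_p))\otimes\CC$. The next lemma rewrites this one with small coefficients.

\begin{lem}\label{relation_lem}
We have $\Lambda(R,b)=\sum_{n\geq1}\sum_{c\in\FF_p^\times}\frac{\gamma(n,c)}{n}\,T_nD_c$, with coefficients satisfying
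\[ \gamma(n,c)\ll \frac{\kappa}{p}\,e^{-n/R}+\Bigl(\frac{\kappa}{\sqrt p}+\mathbf 1_{p\mid n}\Bigr)e^{-nR/p^2}. \]
\end{lem}
\begin{proof}
For a character $\xi$ of $\FF_p^\times$, put $v_\xi=\sum_b\bar\xi(b)D_b$. Then $\GG_\QQ$ acts on $v_\xi$ by $\xi^s\circ\omega$, and the diamond operators act by $\xi^m$. Let $f$ be such that $v_\xi$ has a non-zero component in $V_f$. Then $f$ has character $\xi^m$. For $u\bar u\equiv1\pmod p$ and $t>0$, the matrix $\sm{u}{*}{p}{\bar u}\in\Gamma_0(p)$ gives
\[ \Phi_f\Bigl(\frac up\Bigr)=\Phi_f\Bigl(\frac up+t\sqrt{-1}\Bigr)-\xi^m(\bar u)\,\Phi_f\Bigl(-\frac{\bar u}p+\frac{\sqrt{-1}}{p^2t}\Bigr). \]
Multiply by $\xi^s(u)$ and sum over $u$. By Lemma~\ref{kato_lem}, and since $m-s=r$,
\[ \sum_u\xi^s(u)\,\Phi_f\Bigl(\frac up+t\sqrt{-1}\Bigr)=\sum_u\xi^r(u)\,\Phi_f\Bigl(-\frac up+\frac{\sqrt{-1}}{p^2t}\Bigr). \]
Take $t=1/2\pi R$. As $(p-1)D_b=\sum_\xi\xi(b)v_\xi$, we obtain for every $b$ the identity
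\[ \sum_{n\geq1}\frac{e^{-n/R}}n\sum_u\ee\Bigl(\frac{nu}p\Bigr)T_nD_{bu^s}
 =\sum_{n\geq1}\frac{e^{-4\pi^2nR/p^2}}n\sum_u\ee\Bigl(-\frac{nu}p\Bigr)T_nD_{bu^r}. \]
Replace $b$ by $ba^{-s}$, multiply by $\ee(-a/p)/p$, and sum over $a\in\FF_p^\times$.

On the left, substitute $au$ for $u$. The inner coefficient of $T_nD_{bu^s}$ becomes $\mathbf 1_{nu\equiv1}-1/p$. The first term gives $\Lambda(R,b)$. The second gives the first term of the bound, since $u\mapsto u^s$ is at most $\kappa$-to-one.

On the right, the inner coefficient of $T_nD_{bc}$ is $p^{-1}\sum\ee\bigl(-(a+nu)/p\bigr)$, summed over the solutions of $u^ra^{-s}=c$. As $r$ and $s$ are coprime, these are parametrized by $(a,u)=(a_0y^r,u_0y^s)$ with $y\in\FF_p^\times$. So the coefficient has absolute value at most $1$. If $p\nmid n$, the Laurent polynomial $a_0y^r+nu_0y^s$ is non-constant because $s\neq0$ and $r\neq s$. Weil's bound~\cite{Weil} then shows that the coefficient is $O(\kappa/\sqrt p)$.
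\end{proof}

\subsection{Sums over multiples}
To use Lemma~\ref{relation_lem}, we need to bound $A_n=\sum_c|\la x,T_nD_c\ra|$ on average.

\begin{lem}\label{absolute_lem}
For $p^{7/6}\leq R\leq p^2$ we have
\[ \sum_{n\geq1}\frac{A_n}n\,e^{-n/R}\leq\Omega\,dR\,p^{-1+o(1)}\qquad\text{and}\qquad \sum_{p\mid n}\frac{A_n}n\,e^{-n/R}\leq\Omega\,dR\,p^{-2+o(1)} .\]
\end{lem}
\begin{proof}
The divisor $D_*=\sum_cD_c$ is a sum of $2d_1$ orbits of the diamond operators, each with $(p-1)/2$ points. An isogeny of given degree between two curves without complex multiplication is unique up to sign. So each orbit contributes at most $1$ to $\mult_x(T_nD_*)$. From $|t|=2\max(t,0)-t$ and~\eqref{upper_eq}, we get
\begin{equation}\label{An_eq}
 A_n\leq-\la x,T_nD_*\ra+4\,\Omega d+O\bigl(\Omega\,d\,n\log^2(2n)/p\bigr).
\end{equation}
By Lemma~\ref{kato_lem}, the vector $D_*$ only involves forms $f$ with trivial character and $L(f,1)=0$. For these, the Fricke involution gives
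\[ \sum_n\frac{a_n(f)}n\,e^{-n/R}=\pm\sum_n\frac{a_n(f)}n\,e^{-4\pi^2nR/p}\ll e^{-p^{1/6}} .\]
As $\|D_*\|\leq pd\sqrt\Omega$, the first term of~\eqref{An_eq} contributes negligibly to the first sum. The other two terms give the first bound.

Since $D_*$ is a multiple of the orbit of $x$ under $\GG_\QQ\times\FF_p^\times$, we have $\la x,T_nD_*\ra=\la D_*,T_nD_*\ra/\deg D_*$. In absolute value this is at most $\max_f|a_n(f)|\cdot\la x,D_*\ra$, where $f$ has trivial character. The case $n=1$ of~\eqref{An_eq} gives $\la x,D_*\ra\ll\Omega d$. If $p\mid n$, then $|a_n(f)|=|a_{n/p}(f)|$ because $a_p(f)=\pm1$. So $A_n\ll\Omega dn\log^2(2n)/p$ for these $n$, which gives the second bound.
\end{proof}

For $n$ and $k$ prime to $p$, define the real numbers
\[ \alpha_n=\frac1n\la x,T_nD_{n^{-s}}\ra,\qquad S_k(R)=\sum_{k\mid n,\ p\nmid n}\alpha_n\,e^{-n/R}. \]

\begin{lem}\label{multiples_lem}
Let $R\leq p^{5/3}$ and $1\leq Q^2\leq R\,p^{-5/6+o(1)}$. Then $\sum_k|S_k(R)|=o(\Omega)$, where $k$ runs over the squarefree integers up to $Q$.
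\end{lem}
\begin{proof}
Note that $Q<p$. Let $\mu$ be the M\"obius function. The relation $T_{kn}=\sum_{a\mid(k,n)}\mu(a)\,a\la a\ra T_{k/a}T_{n/a}$ gives
\[ S_k(R)=\frac1k\sum_{a\mid k}\mu(a)\,\bigl\la x,\ T_{k/a}\,\Lambda\bigl(R/ka,\ a^m(ka)^{-s}\bigr)\bigr\ra. \]
Insert Lemma~\ref{relation_lem} and expand $T_{k/a}T_n=\sum_{a'\mid(k/a,n)}a'\la a'\ra T_{M}$, where $k=aa'k'$, $n=a'n'$ and $M=k'n'$. The factor $a'/kn$ equals $1/aa'M$. We have $nka\geq M$ and $n/ka\geq M/Q^2$, and $p\mid n$ if and only if $p\mid M$. Summing over $a,a'\leq Q$ and $k'\mid M$, we find
\[ \sum_k|S_k(R)|\ll\log^2p\ \sum_{M\geq1}\sigma_0(M)\,\frac{A_M}M\Bigl[\frac\kappa p\,e^{-M/R}+\Bigl(\frac\kappa{\sqrt p}+\mathbf 1_{p\mid M}\Bigr)e^{-MR/p^2Q^2}\Bigr], \]
where $\sigma_0(M)$ is the number of divisors of $M$. The terms with $M>p^3$ are negligible, and $\sigma_0(M)\leq p^{o(1)}$ for the others. Apply Lemma~\ref{absolute_lem} with the lengths $p^{5/3}\geq R$ and $p^{7/6+o(1)}\geq p^2Q^2/R$. The result is at most $\Omega\,\kappa d\,p^{-1/3+o(1)}$, which is $o(\Omega)$ by~\eqref{small_eq}.
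\end{proof}

\subsection{The sieve}
We know that $\alpha_1$ is about $\Omega$, while certain long sums of the $\alpha_n$ are $o(\Omega)$. The inequality~\eqref{upper_eq} bounds the $\alpha_n$ only from above. We therefore choose weights that are negative or negligible on composite numbers, and treat the primes separately.

Put $R_0=p^{5/6}$, $R_1=p^{5/3}$, $z_0=\log p/\log\log p$ and $z=p^{5/12}\log p$. Let $\Pi=p^{o(1)}$ be the product of the primes up to $z_0$, and let $\mathcal N$ be the set of positive integers prime to $p\Pi$. Let $\nu(n)$ be the number of primes $\ell\leq z$ dividing $n$, and set
\[ \beta_n=e^{-n/R_0}-\nu(n)\,e^{-n/R_1}. \]
Lemma~\ref{multiples_lem}, applied with $(R,Q)=(R_0,\Pi)$ and $(R_1,\Pi z)$, gives
\begin{equation}\label{sieve_eq}
 \sum_{n\in\mathcal N}\beta_n\alpha_n=\sum_{k\mid\Pi}\mu(k)\Bigl(S_k(R_0)-\sum_{z_0<\ell\leq z}S_{k\ell}(R_1)\Bigr)=o(\Omega).
\end{equation}
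We now bound the left-hand side from below. The term $n=1$ is $(1+o(1))\Omega$ by Lemma~\ref{main_term_lem}. The terms with $\nu(n)=0$ and $n>z^2=R_0\log^2p$ contribute $o(\Omega)$, by the trivial bound $\alpha_n\ll\Omega d\log2n$. Two kinds of terms remain.

\emph{The terms with $\nu(n)\geq1$.} Here $-\nu(n)e^{-n/R_1}\leq\beta_n\leq0$. Let $W'$ be the subgroup of the elements of $W$ that are prime to $\Pi$. By Lemma~\ref{main_term_lem}, these terms contribute at least
\[ -\Omega\Bigl(\sum_{w\in W'}\frac{2^{\nu(w)}}w\sum_{k\in\mathcal N}\frac{2^{\nu(k)}}{k^2}-1\Bigr)-\Omega\,dR_1\,p^{-2+o(1)} .\]
The last term is $o(\Omega)$ by~\eqref{small_eq}, and the sum over $k$ is $1+o(1)$.

The $\FF_2$-vector space $W'$ has dimension $t\leq\log_2d\leq\log p$. By row reduction, there are primes $\ell_1,\dots,\ell_t>z_0$ such that an element of $W'$ is determined by which of them divide it. So the sum over $w$ is at most $\prod(1+2/\ell_i)$. With $z_1=\log p\,\log\log p$, Mertens' theorem gives
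\[ \sum_{i}\frac1{\ell_i}\leq\sum_{z_0<\ell\leq z_1}\frac1\ell+\frac{t}{z_1}=o(1). \]
Hence the terms with $\nu(n)\geq1$ contribute at least $-o(\Omega)$.

\emph{The primes $z<\ell\leq z^2$.} Here $0\leq\beta_\ell\leq1$. These terms add up to $\la x,y\ra$, where
\[ y=\sum_{z<\ell\leq z^2}\frac{\beta_\ell}\ell\,T_\ell D_{\ell^{-s}}\in V. \]
The vector $y$ is fixed by $\ker\lambda$, so $\la x,y\ra=\la D_1,y\ra/d_1$. In the same way $\|D_1\|^2=d_1\la x,D_1\ra$. Using the adjoint of $T_\ell$, we also find
\[ \|y\|^2=d_1\sum_{\ell,\ell'}\frac{\beta_\ell\beta_{\ell'}}{\ell\ell'}\,\la x,T_\ell T_{\ell'}D_{c(\ell,\ell')}\ra \]
for suitable $c(\ell,\ell')\in\FF_p^\times$. Apply~\eqref{upper_eq}, using $T_\ell^2=T_{\ell^2}+\ell\la\ell\ra$. The multiplicity of $x$ is at most $\ell+1$ if $\ell=\ell'$. Otherwise it is at most $1$, and it vanishes unless $\ell\ell'\in W$. Therefore
\[ \frac{\|y\|^2}{d_1\Omega}\leq\sum_{z<\ell\leq z^2}\frac{\ell+1}{\ell^2}+\frac{2|W|}{z^2}+O\Bigl(\frac{d\,z^4\log^2p}{p^2}\Bigr)=\log2+o(1), \]
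by Mertens' theorem and~\eqref{small_eq}. The Cauchy--Schwarz inequality gives $|\la x,y\ra|\leq\bigl(\sqrt{\log2}+o(1)\bigr)\Omega$.

Altogether, the left-hand side of~\eqref{sieve_eq} is at least $\bigl(1-\sqrt{\log2}-o(1)\bigr)\Omega$. Since $\log2<1$ and $\Omega>0$, this is a contradiction for large $p$. Theorem~\ref{thm3} follows, and with it Theorems~\ref{thm1} and~\ref{thm2}. \qed

\section{Applications and a lower bound}\label{sec:appl}
The vanishing of $H^1$ persists when torsion points of other orders are adjoined.

\begin{cor}
If $p>C_\eps d^{3+\eps}$ and $p^j$ divides $N$, then $H^1\bigl(\Gal(F(E[N])/F),E[p^j]\bigr)=0$.
\end{cor}
\begin{proof}
Write $N=p^iN'$ with $p\nmid N'$. By Theorem~\ref{thm1} and the inflation-restriction sequence, a non-zero class restricts to a non-zero equivariant homomorphism from $\Gal\bigl(F(E[N])/F(E[p^i])\bigr)$ to $E[p^j]$. The source is a normal subgroup of $\Gal(F(E[N'])/F)$. So a simple constituent of $E[p]$ is a chief factor of $\Gal(F(E[\ell])/F)$ for some $\ell\mid N'$.

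For $p>5$, Dickson's classification shows that a subgroup of $\GL_2(\FF_\ell)$ acts on each of its chief factors of $p$-power order through a group of order at most $2$. Hence $E[p]$ is reducible, and $\psi$ or $\chi$ becomes trivial over an extension of degree at most $2$. This contradicts Theorem~\ref{thm3}.
\end{proof}

We also obtain a polynomial version of Theorem~B(1) in~\cite{CS}, and an answer to the Grunwald--Wang problem for elliptic curves in the same range.

\begin{cor}
Let $p>C_\eps d^{3+\eps}$ and $i\geq1$. A point of $E(F)$ that is divisible by $p^i$ in $E(F_v)$ for almost all $v$ is divisible by $p^i$ in $E(F)$. Every element of the Tate--Shafarevich group of $E/F$ is divisible by $p^i$ in $H^1(F,E)$.
\end{cor}
\begin{proof}
By Chebotarev's theorem, a class in $H^1\bigl(F,E[p^i]\bigr)$ that is trivial at almost all places lies in $H^1\bigl(G_i,E[p^i]\bigr)=0$. The first claim follows from the Kummer sequence. The second follows from Poitou--Tate duality, as explained in Section~4.1 of~\cite{CS}.
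\end{proof}

Finally, the exponent in Theorem~\ref{thm1} cannot be taken smaller than $1$.

\begin{prop}\label{lower_prop}
For every prime $p\equiv1\pmod4$, there is an elliptic curve over a field of degree $2(p-1)$ with $H^1\bigl(G_2,E[p^2]\bigr)\neq0$.
\end{prop}
\begin{proof}
Take $E\colon y^2=x^3-x$ over $k=\QQ(\sqrt{-1})$ and write $p=\mathfrak p\bar{\mathfrak p}$. The curve has good ordinary reduction at both primes. Their inertia groups therefore generate the full diagonal group acting on $E[\mathfrak p^2]\oplus E[\bar{\mathfrak p}^2]$. Over $F=k(E[\mathfrak p])$ we get $G_2=(1+p\ZZ/p^2)\times(\ZZ/p^2)^\times$. Inflation from the second factor embeds $\Hom\bigl((\ZZ/p^2)^\times,E[\mathfrak p]\bigr)\neq0$ into the direct summand $H^1\bigl(G_2,E[\mathfrak p^2]\bigr)$.
\end{proof}

The exponent $3$ in our proof comes from two opposing constraints. The relation of Lemma~\ref{relation_lem} is only useful when $R_0$ is larger than $d\sqrt p$, while the estimate for the primes needs $dR_0^2$ to be smaller than $p^2$. The best exponent lies between $1$ and $3$, and we do not determine it.

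\end{document}
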